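# Tail Probabilities for Permutation Tests: A Matrix Scaling Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many randomization tests, including linear rank tests and tests with multi-valued instruments, use a statistic $\sum_i a_{i\pi(i)}$ with $\pi$ a random permutation of $n$ units. For general arrays, Normal approximations to its tail have small relative error only out to $o(n^{1/6})$ standard deviations, while large deviation theory gives only the logarithm of the tail. In this paper, we cover the range between the two and sharpen the second. First, we show that a root statistic computed by scaling one matrix to be doubly stochastic equals the Normal score of the exact p-value up to $O(n^{-1/2})$. For bounded, nondegenerate arrays this holds uniformly out to order $n^{1/2}$ standard deviations, and the error is of optimal order. It yields Cramér's theorem for permutation statistics over the full range $o(n^{1/2})$. Second, we give a determinant correction whose relative error vanishes even for exponentially small p-values, which is a Bahadur–Rao theorem for permutation statistics. We conclude with applications to rank statistics and instrumental variables.

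## 1 Introduction

### 1.1 Permutation Tests: Exact but Hard to Compute

Suppose $n$ treatment levels are allocated to $n$ units in random order, and let $a_{ij}$ be the score that unit $i$ contributes if it receives level $j$. Under a sharp null hypothesis the scores are known, so the design alone determines the distribution of their sum. Differences in means, trend tests, correlation coefficients and linear rank statistics all have this form (Hoeffding 1951). So do the tests that are inverted to obtain confidence sets with instrumental variables (Imbens and Rosenbaum 2005).

Knowing the distribution does not mean that one can evaluate it. For an array of zeros and ones, the probability that the sum equals $n$ is the permanent of the array divided by $n!$, and permanents are #P-hard (Valiant 1979). Simulation works at conventional levels, but plain Monte Carlo needs on the order of $1/p$ draws to resolve a p-value $p$. An analyst who tests many outcomes therefore needs an approximation with small *relative* error far into the tail.

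### 1.2 Traditional Approaches to Approximating the Tail

For independent summands the problem has a classical solution. Cramér (1938) obtained a formula whose relative error vanishes out to $x=o(n^{1/2})$ standard deviations, and Bahadur and Ranga Rao (1960) treated $x$ of order $n^{1/2}$. Analogous results exist when there are two, or a fixed number of, treatment levels, since the design then arises from independent assignments by conditioning on a few totals (Robinson 1977, 1982; Hu, Robinson and Wang 2007; Kolassa and Robinson 2011).

Less is known for a general array, where the number of totals grows with $n$. Bolthausen (1984) bounded the absolute error of the Normal approximation, and Tian, Yang and Ding (2025) extended his bound to strata. Relative error is understood for $x=o(n^{1/6})$, for rank statistics (Kallenberg 1982; Seoh, Ralescu and Puri 1985) and for general arrays (Chen, Fang and Shao 2013; Frolov 2022; Liu and Zhang 2023). Most recently, Liu, Liu and Lu (2026) added the third-cumulant correction for bounded arrays. At the other end, Woodworth (1970) found the exponential rate for rank statistics; see also Mukherjee (2016). A rate determines the p-value only up to a factor $e^{o(n)}$. To our knowledge, neither Cramér's full theorem nor the Bahadur–Rao theorem has been available for general arrays.

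### 1.3 Our Contributions

We prove both theorems, with finite-sample error bounds and formulas that contain no permanent. The first result, the root approximation, needs no smoothness, product structure or nonlattice condition. The second, the determinant approximation, identifies the constant factor in the large deviation range. It requires a nonlattice condition, which holds automatically for rank statistics with continuous scores.

The proofs draw on several earlier ideas. The main input is Barvinok's (2017) theorem that permanents do not vanish near positive matrices. Zero-free regions have been used to prove Normal limits (Lebowitz, Pittel, Ruelle and Speer 2016) and to bound sums of correlations (Chen, Liu and Vigoda 2021), and we use them in both ways. Pairing rows to bound a characteristic function appears in Roos (2022). The determinant approximation to a permanent is due to McCullagh (2014); see also Pal (2024). We derive the uniform version that we need from an exact switching identity, which also controls the mean and variance of the tilted statistic. All proofs not given in the text are in the Supplementary Materials at the end.

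## 2 Framework: Notation, Scaling, and Assumptions

### 2.1 Notation

Let $a=(a_{ij})$ be a real $n\times n$ array with $n\ge2$, and let $\pi$ be a uniform random permutation. Subtracting row and column constants only shifts the statistic, so we take all row and column sums of $a$ to be zero. Then
$$S=\sum_{i=1}^n a_{i\pi(i)},\qquad E(S)=0,\qquad \sigma^2=\operatorname{Var}(S)=\frac1{n-1}\sum_{i,j}a_{ij}^2 .$$
Assume $\sigma>0$, and define
$$M=\max_{i,j}|a_{ij}|,\qquad L=\frac1{n\sigma^3}\sum_{i,j}|a_{ij}|^3,\qquad \beta=L+\Big(\frac M\sigma\Big)^3 .$$
Hölder's inequality gives
$$(8n)^{-1/2}\le L\le M/\sigma. \tag{1}$$
We call a sequence of arrays *regular* if $M$ is bounded and $\sigma^2/n$ is bounded away from zero. In that case $\beta$ is of order $n^{-1/2}$.

We write $\bar\Phi$ for the standard Normal upper tail, $\langle a,P\rangle=\sum_{i,j}a_{ij}P_{ij}$, and $\|b\|=\max_{i,j}|b_{ij}|$. An array of the form $f_i+g_j$ is called additive.

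### 2.2 Matrix Scaling

For each real $\theta$, there is a unique doubly stochastic matrix of the form
$$P_{ij}(\theta)=n^{-1}\exp(\theta a_{ij}+f_i+g_j).$$
It is computed by alternately normalizing rows and columns (Sinkhorn 1964). For a doubly stochastic $P$, let $H(P)=\sum_{i,j}P_{ij}\log(nP_{ij})\ge0$. Then $P(\theta)$ attains the maximum in
$$\Lambda(\theta)=\max_P\{\theta\langle a,P\rangle-H(P)\},$$
and
$$\Lambda'(\theta)=\langle a,P(\theta)\rangle,\qquad \Lambda''(\theta)=\min_{f,g}\sum_{i,j}P_{ij}(\theta)(a_{ij}-f_i-g_j)^2>0 .$$

For any $s$ between the extreme values of $S$, define the root
$$r(s)=\big[\,2\min\{H(P):\ \langle a,P\rangle=s\}\,\big]^{1/2}. \tag{2}$$
Given a threshold $s\ge0$, let $\theta\geq 0$ solve $\Lambda'(\theta)=s$. Then $r=r(s)$ satisfies $r^2/2=H(P(\theta))=\theta s-\Lambda(\theta)$. We also use
$$v=\Lambda''(\theta),\qquad u=\theta\sqrt v,\qquad Q=P(\theta)-n^{-1}\mathbf 1\mathbf 1^{\mathsf T},\qquad D=\det(I-Q^{\mathsf T}Q).$$

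### 2.3 Assumptions

Fix any $K>0$. Throughout, $c$ and $C$ are positive constants that depend only on $K$ and may change from line to line. We assume:

- **(A1)** $\beta\le c_0$, for a sufficiently small constant $c_0$ depending only on $K$.
- **(A2)** The threshold is $s=\Lambda'(\theta)$ for some $0\le\theta\le K/M$.

Assumption (A1) says that no small group of scores dominates. Assumption (A2) sets how far into the tail we go. Already with $K=1$ it admits every $s\le c\sigma^2/M$, which is order $n^{1/2}$ standard deviations for regular arrays. Since $K$ is arbitrary, much more is covered. For rank statistics with continuous scores, (A2) reaches any fixed fraction below one of the largest possible value of $S$; see Section 6.1.

## 3 Tail Probabilities Using Matrix Scaling

### 3.1 The Root Approximation

The first approximation refers $r$, in place of $s/\sigma$, to the Normal table.

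**Theorem 1.** *Under (A1) and (A2),*
$$\bar\Phi(r+C\beta)\le \Pr(S>s)\le \Pr(S\ge s)\le\bar\Phi(r-C\beta). \tag{3}$$

The error in the Normal score does not grow as the threshold moves into the tail. On the probability scale, the relative error of $\bar\Phi(r)$ is $O\{\beta(1+r)\}$. For regular arrays it tends to zero whenever the p-value is $e^{-o(n)}$. For exponentially small p-values allowed by (A2), $\bar\Phi(r)$ is correct up to a bounded factor.

The order of the error cannot be improved. For example, let $n$ be divisible by four and let $a_{ij}=\epsilon_i\epsilon_j$, with half of the $\epsilon_i$ equal to $1$ and half equal to $-1$. Then $\Pr(S=0)$ is a central hypergeometric probability of order $n^{-1/2}$. The two middle terms of (3) at $s=0$ therefore differ by order $\beta$.

### 3.2 The Determinant Approximation

To remove the bounded factor, we must exclude statistics supported on a coarse lattice, whose tails move in jumps. Let
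$$\nu(t)=\frac1{n^3}\sum_{i,k,j,l}\sin^2\Big\{\frac t2(a_{ij}+a_{kl}-a_{il}-a_{kj})\Big\},\qquad \nu_T=\min_{1/M\le t\le T}\nu(t).$$
The quantity in parentheses is the change in $S$ when two units exchange treatments. Thus $\nu_T$ is of order $n$ unless these changes are nearly confined to a lattice.

**Theorem 2.** *Under (A1) and (A2), for every $T\ge1/M$,*
$$\Pr(S\ge s)=D^{-1/2}\,e^{(u^2-r^2)/2}\,\bar\Phi(u)\,(1+\varepsilon),\qquad |\varepsilon|\le C\Big(\beta+\frac\theta T+\sigma Te^{-c\nu_T}\Big). \tag{4}$$

The parameter $T$ appears only in the error bound, so the analyst does not choose it. For large $u$, the approximation is asymptotic to
$$\frac{e^{-r^2/2}}{\theta\sqrt{2\pi vD}} .$$
This is the Bahadur–Rao formula with one additional factor, $D^{-1/2}$, which accounts for the constraint that every unit and every treatment level is used exactly once.

## 4 Comparison to Traditional Approximations

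Earlier results are stated in terms of the standardized threshold $x=s/\sigma$. In those terms, Theorem 1 takes the following form.

**Corollary 1.** *There are absolute constants $c,C>0$ such that, if $\beta\le c$ and $0\le x\le c\sigma/M$, then*
$$\frac{\Pr(S\ge x\sigma)}{\bar\Phi(x)}=\exp\Big\{\frac{x^2-r(x\sigma)^2}2\Big\}(1+\varepsilon),\qquad |\varepsilon|\le C\beta(1+x), \tag{5}$$
*and $|x^2-r(x\sigma)^2|\le C(Lx^3+x^2/n)$.*

For regular arrays, (5) has the error $O\{(1+x)/\sqrt n\}$ and the range of Cramér's theorem for independent summands. The exponent plays the role of the entire Cramér series.

The traditional approximations each keep part of (5). Dropping the exponential gives relative error $O\{\beta(1+x^3)\}$ for $x\le c\beta^{-1/3}$. Since $\beta\le2M/\sigma$, this recovers the order of the bound of Chen, Fang and Shao (2013), and it is smaller when a few scores are unusually large. Keeping only the cubic term gives a third-cumulant correction. That omits a term generally of order $x^4/n$, which matters once $x$ reaches $n^{1/4}$. Keeping only $e^{-r^2/2}$ gives the exponential rate.

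Some earlier results cover cases that ours do not. Bolthausen's absolute bound has no $(M/\sigma)^3$ term, and Liu and Zhang (2023) allow random, unbounded entries.

## 5 Extensions

### 5.1 Two-Sided Tests

Lower tails follow by applying the theorems to $-a$. By (2), $r(s)^2$ is convex and vanishes only at zero, so it increases strictly on moving away from zero in either direction. Also, $r\ge c\sigma/M$ at $\theta=\pm1/M$, by (18) below. Applying Theorem 1 to both tails, with $K=1$, shows that under (A1),
$$2\bar\Phi(z+C\beta)\le\Pr\{r(S)>z\}\le2\bar\Phi(z-C\beta),\qquad 0\le z\le c\sigma/M. \tag{6}$$

### 5.2 Stratified Designs

Suppose independent permutations are drawn in strata of sizes $n_g\ge2$, each with its own centered array $a^{(g)}$. Let $S$ be the total, $\sigma^2$ its variance, and $M$ the largest absolute entry. Define $\Lambda$ and $H$ by summing over strata, with a common $\theta$, and let $L=\sigma^{-3}\sum_g n_g^{-1}\sum_{i,j}|a^{(g)}_{ij}|^3$. Then Theorem 1 holds with $\beta$ replaced, in (A1) and in (3), by
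$$\beta^*=L+(M/\sigma)^3+\Big(\sum_g n_g^{-1}\Big)^{1/2}.$$
This is informative when there are a few large strata. The verification is at the end of Section S.4.

## 6 Applications

### 6.1 Application 1: Linear Rank Statistics

Let $\psi$ be a continuous function on $[0,1]^2$ that is not a sum of functions of the separate coordinates. Let $a$ be the centered version of the array $\psi(i/n,j/n)$. Examples include Spearman's correlation, $\psi(x,y)=xy$, and Spearman's footrule, $\psi(x,y)=|x-y|$.

**Corollary 2.** *For every $\eta>0$, the relative error $\varepsilon$ in (4) tends to zero as $n\to\infty$, uniformly over $0\le s\le\max_\pi S-\eta n$.*

*Proof.* The centered version of $\psi$ is continuous and nonzero, so the arrays are regular and $M$ is bounded away from zero.

To check (A2), split the rows into $m$ consecutive blocks of nearly equal size. Average the rows of a maximizing permutation matrix within each block, and call the result $P^*$. Its entries are at most $2m/n$, so $H(P^*)\le n\log(2m)$. By uniform continuity, we can fix $m$ so that $\langle a,P^*\rangle\ge\max S-\eta n/2$ for large $n$. Since
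$$\theta\Lambda'(\theta)\ge\Lambda(\theta)\ge\theta\langle a,P^*\rangle-H(P^*),$$
every threshold in the stated range has $\theta\le2\log(2m)/\eta$.

Next, let $d=\psi(x,y)+\psi(x',y')-\psi(x,y')-\psi(x',y)$ on $[0,1]^4$. Then $\nu(t)/n\to\int\sin^2(td/2)$, uniformly for bounded $t$. The function $d$ is continuous and nonconstant, so this integral is positive for every $t\ne0$. Hence $\nu_T$ grows linearly in $n$ for each fixed large $T$. In (4), let $n\to\infty$ and then $T\to\infty$. ∎

### 6.2 Application 2: Spearman's Rank Correlation

For $\psi(x,y)=xy$, the error in Corollary 2 is $O(n^{-1/2})$. To see this, take $T=\sqrt n$ and note that $M<1/4$. Fix $i,k$ with $|i-k|\ge n/2$; such pairs form a fraction tending to $1/4$ of all pairs. For $4\le t\le\sqrt n$, the number $\omega=t|i-k|/n^2$ lies in $[2/n,n^{-1/2}]$, and
$$\frac1{n^2}\sum_{j,l}\sin^2\frac{\omega(j-l)}2=\frac12\Big\{1-\frac{\sin^2(n\omega/2)}{n^2\sin^2(\omega/2)}\Big\}\ge\frac{1-\sin^2 1}2-o(1).$$
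Thus $\nu_T$ is of order $n$, and all three error terms in (4) are $O(n^{-1/2})$. A single formula therefore has this relative accuracy from the center of the distribution up to any fixed rank correlation below one.

### 6.3 Application 3: A Multi-Valued Instrument

Suppose fixed levels of encouragement $z_1,\dots,z_n$ are assigned in random order, and unit $i$ then takes dose $X_i$ and has outcome $Y_i$. Assume, as in Imbens and Rosenbaum (2005), that the effect is proportional to the dose. That is, $q_i(\tau)=Y_i-\tau X_i$ does not depend on the assignment at the true value $\tau$.

For each candidate $\tau_0$, form the array $a_{ij}=\{q_i(\tau_0)-\bar q(\tau_0)\}(z_j-\bar z)$ and compute the root (2) at the observed statistic. Retain $\tau_0$ if the root is at most $\bar\Phi^{-1}(\alpha/2)$.

At $\tau_0=\tau$ the array is nonrandom, so (6) applies. If these arrays are regular and $\alpha\le 1/2$, the set misses $\tau$ with probability
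$$\alpha\Big[1+O\Big\{\sqrt{\log(1/\alpha)/n}\Big\}\Big]$$
whenever $\log(1/\alpha)=o(n)$. The bound does not involve the strength of the instrument. Bonferroni adjustment is consequently valid asymptotically for $e^{o(n)}$ uniformly regular outcomes, where the Normal approximation supports $e^{o(n^{1/3})}$.

## 7 Discussion

We have shown that one scaled matrix determines the tail of a permutation statistic with the accuracy of the classical theorems for independent sums. The root approximation is the simpler of the two and applies to discrete scores. The determinant approximation is preferable when the p-value is extremely small and the scores are not on a coarse lattice.

The results have three limitations. The constants are not explicit, so the bounds establish orders of accuracy and do not certify a particular p-value. They also depend on $K$, so thresholds very near the maximum of the statistic are excluded. Finally, the array must be known under the null hypothesis, which rules out hypotheses that specify only an average effect.

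## Supplementary Materials

Put $B=K+3$. For a complex array $h$, let
$$Z(h)=\sum_\pi\exp\Big(\sum_ih_{i\pi(i)}\Big),\qquad p_{ij}(h)=\frac1{Z}\frac{\partial Z}{\partial h_{ij}} .$$
For real $h$, let $\mu_h$ be the law on permutations with weights proportional to the terms of $Z(h)$, so that $p_{ij}=\mu_h\{\pi(i)=j\}$. Write $E_\theta$ for expectation under $\mu_{\theta a}$, and $\kappa(z)=\log E e^{zS}$. The symbol $\partial_b$ denotes the derivative in $h$ in a fixed direction $b$.

### S.1 Derivative Bounds

We use the following result of Barvinok (2017).

> For each $0\le\eta<1$ there is $\xi>0$ such that every square complex matrix, of any size, with $|1-\operatorname{Re}w_{ij}|\le\eta$ and $|\operatorname{Im}w_{ij}|\le\xi$ has nonzero permanent.

**Lemma 1.** *There is $\delta\in(0,1]$, depending only on $K$, with the following property. If $\|\operatorname{Re}h\|\le K+2$ and $\|\operatorname{Im}h\|\le\delta/2$, then $Z(h)\ne0$ and, for all complex $b,b'$ with $\|b\|,\|b'\|\le1$,*
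$$c/n\le|p_{ij}|\le C/n,\qquad |\partial_bp_{ij}|+|\partial_b\partial_{b'}p_{ij}|\le C/n. \tag{7}$$

*Proof.* Let $\Omega=\{h:\|\operatorname{Re}h\|<B,\ \|\operatorname{Im}h\|<\delta\}$ and $w_{ij}=e^{h_{ij}}$. By Barvinok's theorem and homogeneity, we may choose $\delta$ so that every matrix with entries $w_{ij}(1+\zeta_{ij})$, where $h\in\Omega$ and $|\zeta_{ij}|\le\delta$, has nonzero permanent, whatever its size.

Perturbing only row $k$ shows that $1+\sum_l\zeta_lp_{kl}\ne0$ whenever all $|\zeta_l|\le\delta$. Since also $\sum_lp_{kl}=1$,
$$1\le\sum_l|p_{kl}|\le1/\delta. \tag{8}$$
The same holds for columns, and for all square submatrices.

Let $Z_{k,l}$ and $Z_{ki,ll'}$ be the permanents with the indicated rows and columns deleted. For $l\ne l'$, expanding along a column gives
$$|Z_{k,l}|\le\sum_{i\ne k}|w_{il'}Z_{ki,ll'}|\le e^{2B}\sum_{i\ne k}|w_{il}Z_{ki,ll'}|\le e^{2B}\delta^{-1}|Z_{k,l'}| .$$
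The last step is (8) for column $l$ of the submatrix without row $k$ and column $l'$. As $p_{kl}=w_{kl}Z_{k,l}/Z$, the numbers $|p_{kl}|$ in any row are within a constant factor of one another. With (8), this proves the first part of (7) on all of $\Omega$.

For the second part, apply Cauchy's estimates to $(z,z')\mapsto p_{ij}(h+zb+z'b')$ on $|z|,|z'|<\delta/4$. ∎

The scaled matrix obeys the same bounds. For real $h$, let $P=P(h)$ be the doubly stochastic scaling of $(e^{h_{ij}})$. Let $\Pi$ be the orthogonal projection onto additive arrays in the inner product $\sum P_{ij}x_{ij}y_{ij}$.

**Lemma 2.** *For real $h$ with $\|h\|\le B$ and real directions $b,b'$, the bounds (7) hold with $P$ in place of $p$. Moreover, $\partial_b\log P=b-\Pi b$, where the logarithm is entrywise.*

*Proof.* Scaling preserves cross ratios, so $P_{ij}P_{kl}/(P_{il}P_{kj})\in[e^{-4B},e^{4B}]$. Multiplying out and summing over $k,l$ gives $e^{-4B}\le nP_{ij}\le e^{4B}$. Consequently $P$ and $P^{\mathsf T}$ shrink the oscillation (maximum minus minimum) of a vector by a factor $1-c$.

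Write $(\Pi b)_{ij}=f_i+g_j$. The normal equations say that the entries of $f+Pg$ and $g+P^{\mathsf T}f$ are weighted means of entries of $b$. Hence
$$\operatorname{osc}f\le(1-c)\operatorname{osc}g+2\|b\|,$$
and likewise with $f$ and $g$ exchanged. Both oscillations are therefore at most $C\|b\|$. Since $f_i+g_j=(f+Pg)_i+g_j-(Pg)_i$, we get $\|\Pi b\|\le C\|b\|$.

The implicit function theorem shows that $P(h)$ is smooth. The array $\log P-h$ is additive, and the margins of $P$ are fixed. Differentiating these two facts gives
$$\partial_b\log P=b-\Pi b,\qquad \partial_b\partial_{b'}\log P=-\Pi\{(b-\Pi b)(b'-\Pi b')\},$$
with the product taken entrywise. The bounds follow. ∎

We now turn these into bounds on cumulants. The third derivative of $\log Z$ is a symmetric trilinear form $\Psi$. By (7), $|\Psi(e,b,b')|\le Cn^{-1}\|b\|\|b'\|$ when $e$ has one entry equal to one and the rest zero.

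Build $a$ from the zero array by inserting its entries in order of increasing absolute value. Inserting $a_{ij}$ changes the value of $\Psi$ on the diagonal by three terms, each at most $C|a_{ij}|^3/n$ in modulus. Thus $|\Psi(a,a,a)|\le CL\sigma^3$. The same argument bounds the second derivative by $C\sigma^2$. It also applies to $\max_P\{\langle h,P\rangle-H(P)\}$, whose gradient is $P(h)$. Hence
$$|\kappa''(z)|+\Lambda''(y)\le C\sigma^2,\qquad |\kappa'''(z)|+|\Lambda'''(y)|\le CL\sigma^3 \tag{9}$$
for real $y$ and complex $z$ with $|y|,|\operatorname{Re}z|\le(K+1)/M$ and $|\operatorname{Im}z|\le\delta/(2M)$.

### S.2 The Tilted Characteristic Function

**Lemma 3.** *For $|\theta|\le(K+1)/M$ and all real $t$, we have $|E_\theta e^{\mathrm itS}|\le e^{-c\nu(t)}$.*

*Proof.* Let $F_{ik}(j,l)\in[0,1]$ be the summand in the definition of $\nu(t)$. It vanishes if $i=k$ or $j=l$. By averaging over pairings, there are $\lfloor n/2\rfloor$ disjoint pairs of rows such that
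$$\sum_{\text{pairs }\{i,k\}}n^{-2}\sum_{j,l}F_{ik}(j,l)\ge\nu(t)/2 .$$
Put $X=\sum_{\text{pairs}}F_{ik}\{\pi(i),\pi(k)\}$.

Condition on the unordered pair of columns assigned to each pair of rows. The orientations within pairs are then independent. Each has probabilities $q$ and $1-q$ with $4q(1-q)\ge e^{-4B}$. The conditional characteristic function of a pair has squared modulus $1-4q(1-q)F_{ik}$. Hence
$$|E_\theta e^{\mathrm itS}|\le E_\theta e^{-\lambda X},\qquad\lambda=e^{-4B}/2 .$$

For $0\le y\le\lambda$, consider the law proportional to $e^{-yX}\mu_{\theta a}$. Transposing two columns changes the weight of a permutation by a factor at most $e^{4B+2}$. Any ordered pair of distinct columns can be carried to any other by at most two transpositions. So each possible value of $\{\pi(i),\pi(k)\}$, taken in order, has probability at least $e^{-8B-4}n^{-2}$.

The mean of $X$ under this law is therefore at least $c\nu(t)$. That mean equals $-\frac d{dy}\log E_\theta e^{-yX}$. Integrating over $[0,\lambda]$ completes the proof. ∎

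Let $d=a_{ij}+a_{kl}-a_{il}-a_{kj}$. Then $|d|\le4M$, and summing over all four indices gives
$$\sum d^2=4n^2\sum a_{ij}^2,\qquad \sum|d|^3\le64n^2\sum|a_{ij}|^3 .$$
We have $\sin^2y\ge y^2/5$ for $|y|\le2$, and $\sin^2y\ge y^2-|y|^3$ for all $y$. These give $\nu(t)\ge t^2\sigma^2/10$ for $|t|\le t_0=\max\{1/M,\,1/(32L\sigma)\}$. Thus
$$|E_\theta e^{\mathrm itS}|\le e^{-ct^2\sigma^2}\quad(|t|\le t_0),\qquad \kappa''(\theta)\ge c\sigma^2, \tag{10}$$
where the second bound follows from the first by letting $t\to0$.

### S.3 Comparing the Tilted Permutation with the Scaled Matrix

**Lemma 4.** *For $|\theta|\le(K+1)/M$,*
$$|\kappa'(\theta)-\Lambda'(\theta)|\le C\sigma/\sqrt n, \tag{11}$$
$$\big|\kappa(\theta)-\Lambda(\theta)+\tfrac12\log D\big|\le C/\sqrt n. \tag{12}$$

*Proof.* **Step 1: a switching identity.** Let $h$ be real with $\|h\|\le K+2$, and put $\rho_{ij}=p_{ij}/P_{ij}$. By Lemmas 1 and 2, $c\le\rho_{ij}\le C$.

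Fix $(k,l)$. Every permutation arises exactly once by taking a permutation with $\pi(k)=l$, choosing a row $i$ (possibly $i=k$), and exchanging the columns of rows $i$ and $k$. If $\pi(i)=j$, the exchange multiplies the weight by the cross ratio $P_{kj}P_{il}/(P_{kl}P_{ij})$. Therefore
$$\frac1{p_{kl}}=\sum_{i,j}\frac{P_{kj}P_{il}}{P_{kl}P_{ij}}\;\mu_h\{\pi(i)=j\mid\pi(k)=l\}.$$
The conditional probability equals $p_{ij}+\partial\log p_{kl}/\partial h_{ij}$. Define
$$(Ax)_{kl}=\sum_{i,j}P_{kj}P_{il}\,x_{ij},\qquad b^{kl}_{ij}=P_{kj}P_{il}/P_{ij}.$$
Multiplying by $P_{kl}$ gives the exact identity
$$1/\rho_{kl}=(A\rho)_{kl}+\partial_{b^{kl}}\log p_{kl}. \tag{13}$$
Here $A$ is an averaging operator whose weights are all at least $\gamma/n^2$, with $\gamma=e^{-8B}$. Also, $\|b^{kl}\|\le C/n$.

**Step 2: first order.** By (7), the last term in (13) is $O(1/n)$. Let $\rho_-,\rho_+$ and $\bar\rho$ be the minimum, maximum and mean of the entries of $\rho$. Evaluating (13) at the minimum and at the maximum gives
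$$1\le(1-\gamma)\rho_-\rho_++\gamma\bar\rho\rho_-+C/n,\qquad 1\ge(1-\gamma)\rho_-\rho_++\gamma\bar\rho\rho_+-C/n .$$
Subtracting yields $\rho_+-\rho_-\le C/n$. Since $\sum_jP_{ij}\rho_{ij}=1$, we have $\rho_-\le1\le\rho_+$. Hence
$$\|\rho-1\|\le C/n. \tag{14}$$
At $h=\theta a$, we have $\kappa'-\Lambda'=\sum a_{ij}P_{ij}(\rho_{ij}-1)$. Its modulus is at most $Cn^{-2}\sum|a_{ij}|\le C\sigma/\sqrt n$, which proves (11).

**Step 3: second order.** Now let $\|h\|\le K+1$, and let $b$ be real with $\|b\|\le1$. For $|y|\le1$, the function $y\mapsto\log\rho_{kl}(h+yb)$ is $O(1/n)$ by (14). Its second derivative is bounded, by Lemmas 1 and 2. Taylor's formula with step $n^{-1/2}$ gives $|\partial_b\log\rho_{kl}|\le Cn^{-1/2}$.

Using Lemma 2 and $b^{kl}_{kl}=P_{kl}$, the last term in (13) is therefore $P_{kl}-(\Pi b^{kl})_{kl}+O(n^{-3/2})$. Put $e=\rho-1$. Since $1/\rho=1-e+O(n^{-2})$,
$$(e+Ae)_{kl}=(\Pi b^{kl})_{kl}-P_{kl}+O(n^{-3/2}). \tag{15}$$

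We solve (15) up to additive arrays. The entries of $P$ are at least $c/n$, so $Q=P-n^{-1}\mathbf 1\mathbf 1^{\mathsf T}$ has operator norm at most $1-c$. Let $R=Q(I-Q^{\mathsf T}Q)^{-1}$, which has zero row and column sums.

With coordinate vectors $\mathbf e_k$, the normal equations for $(\Pi b^{kl})_{ij}=f_i+g_j$ are $f+Pg=P\mathbf e_l$ and $g+P^{\mathsf T}f=P^{\mathsf T}\mathbf e_k$. They are solved by
$$g=(I-Q^{\mathsf T}Q)^{-1}(Q^{\mathsf T}\mathbf e_k-Q^{\mathsf T}Q\mathbf e_l),\qquad f=Q\mathbf e_l-Qg+n^{-1}\mathbf 1 .$$
Here $g_l-R_{kl}$ depends only on $l$, and $f_k-R_{kl}$ depends only on $k$. So the right side of (15) is $2R-Q$, plus an additive array, plus $O(n^{-3/2})$. On the other hand,
$$R+AR=R+PR^{\mathsf T}P=R+QR^{\mathsf T}Q=2R-Q .$$

The operator $x\mapsto x+Ax$ has a bounded inverse in $\|\cdot\|$. Indeed, if $x+Ax=y$, then $\operatorname{osc}x\le\operatorname{osc}y+(1-\gamma)\operatorname{osc}x$, and $2\|x\|\le\|y\|+\operatorname{osc}x$. This operator maps additive arrays to additive arrays, and hence so does its inverse. We conclude that
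$$e=R+\text{(an additive array)}+O(n^{-3/2}). \tag{16}$$

**Step 4: integration.** Take $h=\theta a$ and $\tilde a=a-\Pi a$. By Lemma 2, $P'_{ij}(\theta)=P_{ij}\tilde a_{ij}$. Both $p-P$ and $P'$ have zero margins, so each is orthogonal to additive arrays. Hence
$$\kappa'-\Lambda'=\langle\tilde a,p-P\rangle=\langle e,P'\rangle=\langle R,P'\rangle+O(\sigma/n).$$
The last step uses (16) and $\sum|P'_{ij}|\le(n\Lambda'')^{1/2}\le C\sigma\sqrt n$.

Moreover, $\frac d{d\theta}\log D=-2\langle R,P'\rangle$, and $\kappa$, $\Lambda$ and $\log D$ all vanish at zero. Integrating gives (12), since $|\theta|\sigma/n\le C/\sqrt n$ by (1). ∎

### S.4 Proof of Theorem 1

By (1), (9) and (11), on $|y|\le(K+1)/M$ we have
$$|\kappa'-\Lambda'|\le C\beta\sigma,\qquad|\kappa'''-\Lambda'''|\le C\beta\sigma^3 . \tag{17}$$
Apply Taylor's formula to $\kappa'-\Lambda'$ with step $1/\sigma\le1/M$. Together with (9), (10) and (A1), this gives
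$$|\kappa''(y)-\Lambda''(y)|\le C\beta\sigma^2,\qquad c\sigma^2\le\Lambda''(y)\le C\sigma^2\qquad(|y|\le K/M). \tag{18}$$

Let $W=(S-s)/\sqrt v$ and $\varphi(t)=E_\theta e^{\mathrm itW}$. Since $\sigma/M\ge\beta^{-1/3}$, the bound (9) applies at $z=\theta+\mathrm it/\sqrt v$ when $|t|\le c\beta^{-1/3}$. For such $t$, (9), (17) and (18) give
$$\log\varphi(t)=-t^2/2+O\{\beta(|t|+|t|^3)\},$$
and the remainder is bounded. For $c\beta^{-1/3}<|t|\le t_0\sqrt v$, we have $|\varphi(t)|\le e^{-ct^2}$ by (10), and also $1\le C\beta|t|^3$. In both cases,
$$|\varphi(t)-e^{-t^2/2}|\le C\beta|t|e^{-ct^2}\qquad(|t|\le t_0\sqrt v). \tag{19}$$
As $t_0\sqrt v\ge c/\beta$, Esseen's smoothing inequality shows that the distribution function of $W$ under $\mu_{\theta a}$ is uniformly within $C\beta$ of the standard Normal one.

Undoing the tilt gives
$$\Pr(S\ge s)=e^{\kappa(\theta)-\Lambda(\theta)}\,e^{-r^2/2}\,J,\qquad J=E_\theta\big[e^{-uW}1\{W\ge0\}\big]. \tag{20}$$
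The same formula holds with both inequalities strict, and the rest of this section applies to both versions.

Let $m(x)=e^{x^2/2}\bar\Phi(x)$. The standard bounds on Mills' ratio show that $m(x)$ is of order $1/(1+x)$ and that $|(\log m)'(x)|\le C/(1+x)$ for $x\ge0$. For a standard Normal $W$, the value of $J$ would be $m(u)$. The integrand in $J$ has total variation at most two, so
$$|J/m(u)-1|\le C_1\beta(1+u). \tag{21}$$

We claim that $|\log\{J/m(u)\}|\le C\beta(1+u)$. The upper bound follows from (21), and so does the lower bound when $C_1\beta(1+u)\le1/2$. Otherwise, choose $C_2$ so large that $\mu_{\theta a}(0<W\le C_2\beta)\ge\beta$, which is possible under (A1). Then
$$J/m(u)\ge c\beta(1+u)e^{-C_2\beta u}\ge ce^{-C_2\beta u}.$$
This proves the claim, since $\beta(1+u)$ is bounded below in this case.

Next, (17) gives $|\kappa(\theta)-\Lambda(\theta)|\le C\beta u$. Also,
$$r^2=2\int_0^\theta y\Lambda''(y)\,dy,\qquad u^2=\theta^2\Lambda''(\theta).$$
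For $\theta>0$, (9) and (18) give $c\le r/u\le C$ and $|r-u|\le C\beta u^2$. Hence $|\log m(r)-\log m(u)|\le C\beta u$, which also holds at $\theta=0$. Substituting in (20),
$$\big|\log\Pr(S\ge s)-\log\bar\Phi(r)\big|\le C\beta(1+r), \tag{22}$$
and likewise for $\Pr(S>s)$. Finally, $-(\log\bar\Phi)'(x)\ge c(1+r)$ for $x\ge r-1$. So (22) implies (3) once $c_0$ is small enough. ∎

*Strata.* The functions $\kappa$, $\Lambda$ and $\nu$ add over strata, so (9) and (10) hold as stated. Let $\sigma_g^2$ be the variance in stratum $g$. Summing (11) gives
$$|\kappa'-\Lambda'|\le C\sum_g\sigma_g n_g^{-1/2}\le C\sigma\Big(\sum_gn_g^{-1}\Big)^{1/2}.$$
Thus (17) holds with $\beta^*$, and the remainder of the proof is unchanged.

### S.5 Proof of Theorem 2

By (1), (12) and (20), it suffices to bound $|J/m(u)-1|$ by the right side of the inequality in (4). If $u\le1$, this is (21). Also, $\beta\le2M/\sigma$ and $u\le C\sigma/M$, so the right side of (21) is bounded. This settles the case where $\theta/T$ exceeds any fixed positive constant. We may therefore assume that $u>1$ and that $\theta/T$ is sufficiently small.

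We use Ganelius' form of the smoothing inequality (Tenenbaum 2015, Chapter II.7).

> If $\Delta$ is a bounded, integrable real function with Fourier transform $\hat\Delta$, and $\Delta(y)-\Delta(x)\le\epsilon$ whenever $x\le y\le x+1/U$, then $\sup|\Delta|\le C\big(\epsilon+\int_{-U}^U|\hat\Delta(t)|\,dt\big)$ for an absolute constant $C$.

Let $G(x)=E_\theta[e^{-u(W-x)}1\{W\ge x\}]$, and let $G_0$ be the same function for a standard Normal $W$. Put $\Delta=G-G_0$ and $N=u\sup|\Delta|$. Then
$$\Delta(0)=J-m(u),\qquad \hat\Delta(t)=\frac{\varphi(t)-e^{-t^2/2}}{u+\mathrm it}.$$
Both $G_0$ and $|G_0'|$ are at most $1/u$. Since $e^{-ux}G(x)$ is nonincreasing, $G(y)-G(x)\le u(y-x)\sup G$ for $y\ge x$. Hence $\Delta(y)-\Delta(x)\le(N+2)(y-x)$.

Apply the smoothing inequality with $U=T\sqrt v$ and multiply by $u$. Since $u/U=\theta/T$,
$$N\le C(N+2)\frac\theta T+C\int_{-U}^U|\varphi(t)-e^{-t^2/2}|\,dt .$$
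By (19), the range $|t|\le\sqrt v/M$ contributes at most $C\beta$ to the integral. On the remaining range, the Gaussian term contributes at most $C\beta$, because $\sqrt v/M\ge c\beta^{-1/3}$. By Lemma 3, $\varphi$ contributes at most $2Ue^{-c\nu_T}$ there.

Absorbing the term $CN\theta/T$ into the left side gives
$$N\le C\big(\beta+\theta/T+\sigma Te^{-c\nu_T}\big).$$
Since $m(u)\ge c/u$, we have $|J/m(u)-1|\le CN$. ∎

### S.6 Proof of Corollary 1

Take $K=1$. By (18), each $0\le x\le c\sigma/M$ corresponds to some $\theta\le Cx/\sigma\le1/M$. We have $\Lambda''(0)=\sigma^2(1-1/n)$, so (9) gives $\Lambda''=\sigma^2\{1+O(Lx+1/n)\}$ on $[0,\theta]$.

Now $x\sigma=\int_0^\theta\Lambda''(y)\,dy$ and $r^2=2\int_0^\theta y\Lambda''(y)\,dy$. For $x>0$, it follows that $c\le r/x\le C$ and $r/x=1+O(Lx+1/n)$. This proves the bound on $|x^2-r^2|$. It also shows that $|\log m(r)-\log m(x)|\le C\beta(1+x)$. Substituting in (22) gives (5), because $\beta(1+x)$ is bounded. ∎
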